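\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\one}{\mathbf 1}

\title{\sffamily\bfseries Asymptotics for tetrahedral newforms of weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the number of weight one newforms of tetrahedral type and level at most $X$ is asymptotic to $CX(\log X)^5$, with an explicit constant $C$. The main input is a level of distribution, in the form of an upper bound, for the $2$-torsion in class groups of cyclic cubic fields. We deduce it from effective equidistribution for the group $G_2$.
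\end{abstract}

\section{Introduction}
\subsection{Main results}
A holomorphic newform of weight one is \emph{tetrahedral} if its Galois representation has projective image $A_4$. Let $T(X)$ be the number of normalized tetrahedral newforms of level at most $X$, with arbitrary nebentypus. Our main theorem determines $T(X)$ asymptotically.

\begin{theorem}\label{thm:main}
As $X\to\infty$ we have
\[
T(X)\sim \frac1{7680}\prod_p\Big(1-\frac1p\Big)^6\mm_p\cdot X(\log X)^5,
\]
where the primes are taken in increasing order, $\mm_2=37/16$, $\mm_3=194/81$, and for $p\ge5$
\[
\mm_p=\begin{cases}
1+9p^{-1}-6p^{-2}-4p^{-3},&p\equiv1\bmod 3,\\
1+3p^{-1}-2p^{-2}-2p^{-3},&p\equiv2\bmod 3.
\end{cases}
\]
\end{theorem}

Riemann--Roch does not give the dimension of spaces of weight one forms. The dihedral forms are described by class field theory, and the problem of counting the remaining \emph{exotic} forms (tetrahedral, octahedral and icosahedral) goes back to Serre \cite{Serre}. Duke \cite{Duke} proved the first power saving bounds. Michel--Venkatesh \cite{MV} showed that there are $O(N^{2/3+\epsilon})$ tetrahedral forms of level $N$ and given character. For octahedral forms, Ellenberg \cite{Ellenberg} obtained upper bounds on average over the level, and Bhargava--Ghate \cite{BG} proved that the average over prime levels is bounded.

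We know of no result in the literature that gives even the exponent of $X$ in Theorem \ref{thm:main}. The obstacle is class group torsion. For a cyclic cubic field $K$, let $f_K$ be the product of the ramified primes other than $3$, and put $h_2(K):=\#\mathrm{Cl}(K)[2]$. Each unramified quadratic extension of $K$ gives rise to $2^{\omega(f_K)}$ tetrahedral Artin representations of conductor $O(f_K)$. The pointwise bound of Bhargava--Shankar--Taniguchi--Thorne--Tsimerman--Zhao \cite{BSTTTZ} gives only $\sum_{f_K\le F}h_2(K)\ll F^{1.557}$. Even the optimal bound for this sum would not suffice, since the number of twists grows exponentially with $\omega(f_K)$. We therefore prove a bound that is uniform with respect to divisibility of the conductor.

\begin{theorem}\label{thm:lod}
There are absolute constants $\theta,A>0$ such that, for all $F\ge 1$ and all squarefree $e\le F^\theta$,
\[
\sum_{\substack{F<f_K\le 2F\\ e\mid f_K}}h_2(K)\ll\frac{2^{\omega(e)}}{e}\,F(\log\log F)^{A}.
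\]
\end{theorem}

Throughout, $K$ runs over cyclic cubic fields, and $\log\log x$ stands for $\log\log(x+20)$. Theorem \ref{thm:lod} has the following consequence, in which the power of $\log F$ is sharp because $h_2(K)\geq1$.

\begin{theorem}\label{thm:weighted}
For each $\kappa\ge1$ and all $F\ge2$ we have
\[
\sum_{f_K\le F}\kappa^{\omega(f_K)}h_2(K)\ll_\kappa F(\log F)^{\kappa-1}(\log\log F)^A.
\]
\end{theorem}

\subsection{Overview of this paper}
Twisting by Dirichlet characters reduces Theorem \ref{thm:main} to the behavior as $s\to1^+$ of a Dirichlet series over $A_4$-extensions. In \S\ref{sec:count} we fix the cubic subfield and apply Poisson summation on Galois cohomology. The zero frequency has size $(s-1)^{-5}$. The other frequencies are again indexed by $A_4$-extensions, but they carry smaller weights, and Theorem \ref{thm:weighted} shows that they are negligible. This device, in which a nearly sharp a priori bound controls a dual sum of the same shape as the original, is used by Koymans--Lemke Oliver--Sofos--Thorne \cite[\S2]{KLST} for the $6$-torsion of quadratic fields.

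We prove Theorems \ref{thm:lod} and \ref{thm:weighted} in \S\ref{sec:lod}. We start from the familiar fact that a square root of the inverse different gives a unimodular trace form (see for example \cite{Wood}). Rational points on conics show that the resulting ternary lattices are rarely skew. That argument cannot detect the condition $e\mid f_K$, because a typical conic has only a few relevant points.

Instead, we attach to a class and a pair of vectors a null plane for a fixed $G_2$-structure on $\Q^7$. The Kneser neighbor \cite{Kneser} of a fixed lattice along this plane has two unusually short vectors. The condition $e\mid f_K$ restricts the number of neighbors that can occur. Each neighbor lies on a closed orbit of $\mathrm{SO}(1,2)$, and the theorem of Einsiedler--Margulis--Venkatesh \cite{EMV} shows that short vectors are no more frequent along this orbit than Haar measure predicts. The relation between null planes and isotropic planes in a symplectic six-dimensional space is known in algebraic geometry; compare \cite{KR}.

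\section{The level of distribution of $2$-torsion}\label{sec:lod}
In this section $F$ is large and $F<f=f_K\le2F$. We put
\[
R:=F^\theta,\qquad Z:=R^J,
\]
where $J$ is a large absolute constant, and $\theta$ is then chosen sufficiently small.

\subsection{Initial observations}
Let $E=\Q(\sqrt{-3})$, with ring of integers $\OO=\Z[\zeta_3]$. For a $\Q$-vector space $Y$, a bar denotes conjugation on the second factor of $Y\otimes E$. For each $K$ we fix $\tau\in K\otimes E$ and $\pi\in\OO$ with
\[
K\otimes E=E(\tau),\qquad\tau^3=\pi^2\bar\pi,\qquad\tau\bar\tau=\pi\bar\pi=f.
\]
One may take for $\tau$ a cubic Gauss sum, divided by $3$ if $3$ ramifies. Then $\tau^2=\pi\bar\tau$ and $\Tr\,\tau=0$, where $\Tr$ is the trace of $K/\Q$, extended $E$-linearly.

Let $\ff$ be the ideal of $K$ with $\ff^3=(f)$. The different $\mathfrak d$ is a square, and $\ff^2\mid\mathfrak d\mid9\ff^2$. Since $\ff$ divides $\tau$, and $\Tr(\tau(\xi\bar\tau+\bar\xi\tau))=3f\xi$ for $\xi\in\OO$, we have
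\begin{equation}\label{eq:tau}
3\tau\ff^{-1}\subset\OO_K\otimes\OO,\qquad 3f\OO\subset\Tr(\tau\OO_K)\subset f\OO.
\end{equation}

The elements $\delta\in K^\times/K^{\times2}$ of positive norm for which $(\delta)$ is a square form a group of order $4h_2(K)$. By the Armitage--Fr\"ohlich theorem \cite{AF}, the $2$-ranks of the narrow and ordinary class groups differ by at most one. Equivalently, the signatures of the generators of square ideals span a space of dimension at least two. So at least half of our elements $\delta$ are not totally positive. For these we call $(K,\delta)$ a \emph{class}. It suffices to bound the number of classes with $e\mid f$.

Given a class, define the fractional ideal $I$ by $\delta I^2\mathfrak d=\OO_K$. The form $x\cdot y:=\Tr(\delta xy)$ is unimodular on $I$, of signature $(1,2)$. Hence $I$ is isometric to
\[
W_\Z:=\langle1,-1,-1\rangle.
\]
We fix an isometry, so that $K$ acts on $W:=W_\Z\otimes\Q$ by self-adjoint operators. Put
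\[
\Lambda:=\ff^{-1}I,\qquad\|y\|^2:=\sum_{i=1}^3|\delta_i|y_i^2,
\]
where $i$ indexes the real embeddings of $K$. The lattice $\Lambda$ has covolume $1/f$. We call the class \emph{skew} if $\Lambda$ has a nonzero vector with $\|y\|\le F^{-1/3}R^{-1}$.

\subsection{Bounding the skew classes}
\begin{lemma}\label{lem:skew}
The number of skew classes is $\ll_\epsilon F^{1+\epsilon}R^{-3}+F^{5/6+\epsilon}$.
\end{lemma}

\begin{proof}
Put $u=\bar\tau/\tau$. The lattice $\Z+\{\xi u+\bar\xi\bar u:\xi\in\OO\}$ has discriminant $81$ and lies in $\ff^{-1}$, so its index divides $9$. A short vector $y$ therefore gives
\[
\beta:=81f\delta y^2=a+\xi u+\bar\xi\bar u,\qquad a\in\Z,\quad\xi\in\OO,\quad |a|,|\xi|\ll Y:=F^{1/3}R^{-2}.
\]
The triple $(a,\xi,\pi)$ determines the class. Write $n=\xi\bar\xi$. Since $f\,\Nm\beta$ is a square, there is an integer $z\ll F^{1/2}Y^{3/2}$ with
\begin{equation}\label{eq:conic}
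z^2=(a^3-3an)\pi\bar\pi+\xi^3\bar\pi^2+\bar\xi^3\pi^2.
\end{equation}
For fixed $(a,\xi)$ this is a conic in $(\pi,z)$, whose determinant is a constant multiple of
\[
\Delta(a,\xi)=(a^2-n)^2(a^2-4n).
\]
The solution is primitive, because $f$ is squarefree.

\emph{The nonsingular conics.} An integral ternary quadratic form of determinant $\Delta\neq0$, whose $2\times2$ minors have greatest common divisor $\Delta_0$, has
\[
\ll_\epsilon|\Delta|^\epsilon\Big(1+\big(B_1B_2B_3\Delta_0^{3/2}/|\Delta|\big)^{1/3}\Big)
\]
primitive zeros with $|x_i|\le B_i$; see \cite[Theorem 6]{BHB}. Write $(a,\xi)=g(a',\xi')$ with $(a',\xi')$ primitive. A prime other than $3$ which divides $\xi'^3$ divides $\xi'$, and $9\mid\xi'^3$ implies $3\mid\xi'$. So the binary form in \eqref{eq:conic} has content $O(g^3)$, and $\Delta_0\ll g^3$. The number of solutions is thus
\[
\ll F^\epsilon\big(1+F^{1/2}(Y/g)^{1/2}|\Delta(a',\xi')|^{-1/3}\big).
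\]
For fixed $a'$ we have $\sum_{\xi'}|\Delta(a',\xi')|^{-1/3}\ll F^\epsilon$, by the divisor bound and H\"older's inequality. Summing over $a'$ and $g$ gives $O(F^\epsilon(Y^3+F^{1/2}Y^{3/2}))=O(F^{1+\epsilon}R^{-3})$.

\emph{The singular conics.} If $a^2=4n$, write $2\xi/a=\lambda/\bar\lambda$ by Hilbert's Theorem 90. If $a^2=n$, write $-\xi/a=\lambda/\bar\lambda$. We take $\lambda\in\OO$ primitive, so that $|\lambda|^2\ll Y$, and put $\vartheta=\lambda\bar\tau+\bar\lambda\tau\in\OO_K$.

In the first case $\beta\in\Q^\times\vartheta^2$. Then $\delta$ is a square, which we have excluded. In the second case $\beta\in\Q^\times\vartheta^{-1}$, and
\[
\Nm\vartheta=f(\bar\lambda^3\pi+\lambda^3\bar\pi).
\]
For $p\nmid3f$, the valuations of $\vartheta$ above $p$ all have the same parity. One of them is zero, as $\Tr(\tau\vartheta)=3f\lambda$, so all are even. A prime $p\mid f$ can divide $\bar\lambda^3\pi+\lambda^3\bar\pi$ only if $p\mid\lambda\bar\lambda$. Hence
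\[
\bar\lambda^3\pi+\lambda^3\bar\pi=kr^2,\qquad k\mid3\lambda\bar\lambda,\quad r\ll|\lambda|^{3/2}F^{1/4}.
\]
The left side is a linear form in $\pi$ of size $\asymp|\lambda|^3\ll F^{1/2}$ and bounded content. So each $(\lambda,k,r)$ gives $O(F^{1/2}|\lambda|^{-3})$ values of $\pi$. The total is $\ll F^{3/4+\epsilon}Y^{1/4}\le F^{5/6+\epsilon}$.
\end{proof}

\subsection{From classes to null planes}\label{ss:null}
Define the cross product on $W$ by $(y\times y')\cdot y''=\det(y,y',y'')$, and extend both products $E$-bilinearly. For a self-adjoint operator $U$ we have
\begin{equation}\label{eq:cross}
Uy\times y'+y\times Uy'=(\mathrm{tr}\,U-U)(y\times y'),\qquad Uy\times Uy'=\mathrm{adj}(U)(y\times y').
\end{equation}
As $y,y'$ run over $\Lambda$, the vector $x=y\times y'$ runs over $f^{-1}\ff I=\ff^{-2}I$. Put
\[
c=c(y,y'):=9f\;x\cdot\tau x=9f\,\Tr(\delta x^2\tau).
\]
By \eqref{eq:tau}, the values of $c$ lie in $\OO$, and they generate a group containing $54\OO$.

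Identify $K\otimes\R$ with $\R^3$ by the coordinates $|\delta_i|^{1/2}y_i$, and let $\mathcal B\subset\R^6$ be the ball of radius $1/100$ about $((0,1,0),(0,0,1))$. We call $(y,y')\in\Lambda^2$ a \emph{good pair} if:
\begin{itemize}
\item it lies in $Zf^{-1/3}\mathcal B$;
\item $c$ is coprime to $f$, and is not divisible by $4$, by $81$, or by any rational prime $p\ge5$.
\end{itemize}
Every conjugate of $\tau$ has absolute value $f^{1/2}$. So if $q$ denotes the part of $c\bar c$ prime to $6$, then every good pair satisfies
\begin{equation}\label{eq:q}
q\asymp c\bar c\asymp Z^8F^{1/3}.
\end{equation}

\begin{lemma}\label{lem:good}
A class which is not skew has $\gg Z^6(\log\log F)^{-8}$ good pairs.
\end{lemma}

\begin{proof}
The successive minima of $\Lambda$ lie between $F^{-1/3}R^{-1}$ and $O(F^{-1/3}R^2)$. For $d\ll Z^{1/4}$, each residue class of $\Lambda^2$ modulo $d$ therefore has $\mathrm{vol}(\mathcal B)(Z/d)^6(1+O(dR^2/Z))$ points in our ball. Fix a class modulo $324$ on which $4\nmid c$ and $81\nmid c$.

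For $p\mid f$, the polynomial $c\bar c$ is nonzero modulo $p$ and has degree $4<p$ in $x$. So the excluded classes modulo $p$ have density less than $1$ and at most $8/p$. For $p\nmid6f$, the condition $p\mid c$ says that $x_1^2=x_2^2=x_3^2$ in an orthonormal eigenbasis for $K$ over $\overline{\mathbb F}_p$. This has density less than $1$ and $O(p^{-2})$. If $J$ is large, the fundamental lemma of the sieve gives $\gg Z^6(\log\log F)^{-8}$ pairs that satisfy the conditions at all $p\le R^7$.

There are $O(1)$ primes $p>R^7$ dividing $f$, and each excludes $O(Z^6R^{-7})$ pairs. For the other large primes, write $c=c_1+c_2\zeta_3$ in terms of a reduced basis of $\Lambda^2$. The polynomials $c_1,c_2$ have coefficients of size $F^{O(1)}$ and no common factor apart from a divisor of $54$, and the variables are $O(ZR)$. By the uniform version of Ekedahl's sieve \cite[Lemma 2.1]{BHB2}, there are $O((ZR)^6R^{-7}\log F)$ pairs for which some $p>R^7$ divides $c$. Both quantities are negligible.
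\end{proof}

We now introduce a structure that does not depend on the class. Let
\[
V:=(W\otimes E)\oplus\Q,\qquad L_0:=(W_\Z\otimes\OO)\oplus\Z,
\]
and write vectors as $v=(w,t)$. On $W\otimes E$ consider the alternating forms
\begin{align*}
\varpi(w,w')&=\Tr_{E/\Q}\big(w\cdot\bar w'/\sqrt{-3}\big),\\
\psi(w,w',w'')&=\Tr_{E/\Q}\big(\det(\bar w,w',w'')+\det(w,\bar w',w'')+\det(w,w',\bar w'')\big).
\end{align*}
The $3$-form $\Omega:=\psi+\varpi\wedge dt$ is integral on $L_0$. In the coordinates $a=w-\zeta_3\bar w$ and $b=w-\bar\zeta_3\bar w$ on $V\otimes\CC$, taken in an orthonormal basis of $W\otimes\CC$, we have
\[
\sqrt{-3}\,\Omega=db_1db_2db_3-da_1da_2da_3+\frac1{\sqrt{-3}}\sum_i da_i\,db_i\,dt.
\]
Up to scaling the coordinates, this is the standard $3$-form on the imaginary split octonions (see \cite{SV}). Its stabilizer $\mathbf G\subset\mathrm{SL}(V)$ has type $G_2$ and preserves the quadratic form
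\[
Q(v)=3\,a\cdot b-t^2=3(w\cdot w+w\cdot\bar w+\bar w\cdot\bar w)-t^2.
\]
The associated bilinear form $\langle\,,\rangle$ is integral on $L_0$, and unimodular away from $6$. The group $\mathbf G$ contains $\mathrm{SO}(W)$, so it is isotropic over $\Q$ and hence split.

The plane $\Pi$ spanned by $v,v'$ is \emph{null} if $\Omega(v,v',\cdot)=0$. Explicitly, this means
\begin{equation}\label{eq:null}
\varpi(w,w')=0,\qquad\sqrt{-3}\,(w\times w'+\bar w\times w'+w\times\bar w')=t'w-tw'.
\end{equation}
The null planes form a single $\mathbf G(\CC)$-orbit, which contains the $(a_1,b_2)$-coordinate plane. From this example we read off that
\begin{equation}\label{eq:nullfacts}
Q|_\Pi=0,\qquad\Omega(\Pi,\Pi^\perp,\Pi^\perp)=0,\qquad\{u:\Omega(u,\Pi,\cdot)=0\}=\Pi.
\end{equation}
For a rational null plane we write $\Pi_\Z=\Pi\cap L_0$.

\begin{lemma}\label{lem:plane}
Let $(y,y')$ be a good pair, and put $w=3\bar c\tau y$ and $w'=3\bar c\tau y'$.
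\begin{enumerate}
\item There are unique $t,t'\in\Q$ such that $v=(w,t)$ and $v'=(w',t')$ span a null plane $\Pi$. They generate a sublattice of $\Pi_\Z$ whose index is bounded and is supported at $2$ and $3$.
\item The triple $(c,v,v')$ determines the class, the action of $K$ on $W$, and the pair $(y,y')$.
\item Fix $c$ and $e$. As the class with $e\mid f$, the isometry $I\simeq W_\Z$ and the good pair vary, the reduction of $\Pi_\Z$ modulo $qe$ takes $\ll2^{\omega(e)}qe^4(\log\log F)^3$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu=3\bar c$, $U=\bar\mu\bar\tau/(\mu\tau)=(c/\bar c)\tau/\pi$ and $n=w\times w'$. Then $U$ is self-adjoint with trace zero, $\bar w=Uw$ and $\bar w'=Uw'$. By \eqref{eq:cross},
\begin{equation}\label{eq:n}
n=\mu^2\tau^2x,\qquad n\cdot n=9\pi\bar c^4c.
\end{equation}

(1) The first equation in \eqref{eq:null} holds since $w\cdot\bar w'=\mu\bar\mu f\,y\cdot y'$ is rational. By \eqref{eq:cross}, the second reads
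\begin{equation}\label{eq:null2}
\sqrt{-3}\,(1-U)n=t'w-tw'.
\end{equation}
After division by $\mu\tau$ this becomes $\sqrt{-3}(\mu\tau-\bar\mu\bar\tau)x=t'y-ty'$. The left side lies in $W$, and it is orthogonal to $x$ because $\mu c$ is rational. So there is a unique solution $t,t'\in\Q$. The vectors $w,w'$ are integral by \eqref{eq:tau}, and then $Q(v)=Q(v')=0$ gives $t,t'\in\Z$.

The index of $\Z v+\Z v'$ in $\Pi_\Z$ divides the vector $n$. By \eqref{eq:n} it is bounded at $2$ and $3$. For $p\ge5$, choose $\pp\mid p$ in $E$ with $\pp\nmid\bar c\pi$. If $p\mid f$, then $n\cdot n$ is a unit at $\pp$. If $p\nmid f$, then $\mu\tau$ is a unit at $\pp$ and $p\nmid x$. In both cases $\pp\nmid n$, so $p$ does not divide the index.

(2) As $n\cdot n\ne0$, a self-adjoint operator of trace zero is determined by its values at $w$ and $w'$. So we know $U$, and hence the operator $\tau/\pi$. Its cube $\bar\pi/\pi$ determines $\pm\pi$ and thus $K$. This recovers the action of $K$ on $W$, and with it $\delta$, $y$ and $y'$.

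(3) All primes dividing $qe$ split in $E$, and the reduction of $w$ modulo $p^k$ is determined by that of $(w,\bar w)$ modulo $\pp^k$.

If $p^k\,\|\,q$, take $\pp\mid c$. Modulo $\pp^k$ we have $U=0$ and $\bar w=\bar w'=0$. The vectors $w,w'$ span $n^\perp$, with $n$ primitive and isotropic, and \eqref{eq:null2} determines $t$ as a linear function on $n^\perp$. This leaves at most $p^k+p^{k-1}$ possibilities.

If $p\mid e$, take $\pp\mid\bar\pi$; there are two choices for $\pp$. The element $U$ is a uniformizer of $K\otimes E$ above $\pp$, so it reduces to a regular nilpotent self-adjoint operator. Such an operator is strictly triangular for a flag $\ell\subset\ell^\perp$ with $\ell$ isotropic, so there are at most $p^2(p+1)$ of them. By \eqref{eq:null2}, the point $n$ lies on the smooth conic $n\cdot(1-U)n=0$, and $(U,n)$ determines the plane. This leaves at most $2p^2(p+1)^2$ possibilities. Multiplying these bounds completes the proof.
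\end{proof}

\subsection{Equidistribution of the neighboring lattices}
For a rational null plane $\Pi$ and an integer $m\geq1$ prime to $6$, define
\[
L(\Pi,m):=m^{-1}\Pi_\Z+(\Pi^\perp\cap L_0)+mL_0.
\]
A basis adapted to $\Pi\subset\Pi^\perp$ shows that this lattice has the same covolume as $L_0$ and meets $\Pi$ in $m^{-1}\Pi_\Z$. By \eqref{eq:nullfacts}, both $\Omega$ and $\langle\,,\rangle$ are integral on it.

Put $G=\mathbf G(\R)$. By the finiteness theorem of Borel--Harish-Chandra \cite{BHC}, the pairs $(L(\Pi,m),\Omega)$ fall into finitely many isomorphism classes. So all these lattices lie in a fixed finite union $\mathcal X$ of spaces $G/\Gamma_i$, with $\Gamma_i$ congruence subgroups. Fix a Euclidean norm on $V\otimes\R$, and write $\lambda_1\le\lambda_2\le\dots$ for the successive minima.

\begin{lemma}\label{lem:neighbor}
\begin{enumerate}
\item Given $\Pi_\Z$ modulo $m$, there are at most $m$ possibilities for $L(\Pi,m)$.
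\item Let $L=L(\Pi,m)$ and $g\in G$. If both minima of $g(L\cap\Pi)$ are $\asymp\eta$, with $\eta\le1$, then $\lambda_1(gL)\asymp\lambda_2(gL)\asymp\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lattice $(\Pi^\perp\cap L_0)+mL_0$ consists of the $u\in L_0$ with $\langle u,\Pi_\Z\rangle\subset m\Z$, so it depends only on $\Pi_\Z$ modulo $m$. Let $v_1,v_2$ be a basis of $\Pi_\Z$. A congruent plane has a basis $v_j+mu_j$, and its lattice is determined by the matrix $(\langle v_i,u_j\rangle)$ modulo $m$. This matrix is alternating, since both planes are isotropic.

(2) It suffices to show that $u\in L$ lies in $\Pi$ if $|gu|$ is at most a small constant $\epsilon_0$. Let $v_1,v_2$ be a basis of $L\cap\Pi$ with $|gv_i|\ll\eta$. The integers $\langle u,v_i\rangle$ are $O(\epsilon_0)$, so $u\in\Pi^\perp$. Define $r_i$ by $\langle r_i,\cdot\rangle=\Omega(u,v_i,\cdot)$. Then $r_i\in\Pi$ by \eqref{eq:nullfacts}, a bounded multiple of $r_i$ lies in $L$, and $|gr_i|\ll\epsilon_0\eta$. Hence $r_1=r_2=0$, and $u\in\Pi$ by \eqref{eq:nullfacts}.
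\end{proof}

Let $H=\mathrm{SO}(W\otimes\R)^\circ\subset G$. An endomorphism of $V\otimes\R$ that commutes with $H$ has the shape
\begin{equation}\label{eq:commutant}
(1\otimes\alpha)\oplus b,\qquad\alpha\in\mathrm{End}_\R(E\otimes\R),\quad b\in\R.
\end{equation}
The form $\psi$ is the tensor product of $\det$ with a binary cubic form having distinct roots. So if \eqref{eq:commutant} lies in $\mathfrak g=\mathrm{Lie}(G)$, then $\alpha=0$ and $b=0$. Thus $H$ has trivial centralizer in $\mathfrak g$, and the results of \cite{EMV} apply.

To state them, let $H\subset S\subset G$ be connected, and let $X_1,\dots,X_r$ be a basis of $\mathfrak s=\mathrm{Lie}(S)$. Write $\mathsf B$ for the Killing form of $\mathfrak g$, and put $\mathfrak g_L=\mathfrak g\cap\mathrm{End}(L)$. The \emph{discriminant} of a closed orbit $S\cdot L$ is the least $N\ge1$ with
\begin{equation}\label{eq:disc}
N\,\frac{(X_1\wedge\dots\wedge X_r)^{\otimes2}}{\det(\mathsf B(X_i,X_j))}\in(\wedge^r\mathfrak g_L)^{\otimes2}.
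\end{equation}

\begin{theorem}[{\cite[Theorem 1.3, \S3.4 and \S17.3]{EMV}}]\label{thm:EMV}
There are finitely many connected groups $H\subset S\subset G$, all semisimple without compact factors. There are $\sigma_0,V_0>0$ and a Sobolev norm $\mathcal S$ on $C_c^\infty(\mathcal X)$ with the following properties.
\begin{enumerate}
\item Let $\nu_L$ be the invariant probability measure on a closed orbit $H\cdot L$, and let $V_1\ge V_0$. Then for some $S$ the orbit $S\cdot L$ is closed and has volume at most $V_1$, and its invariant probability measure $\nu$ satisfies $|\nu_L(\phi)-\nu(\phi)|\le V_1^{-\sigma_0}\mathcal S(\phi)$ for all $\phi$.
\item A closed orbit $S\cdot L$ of discriminant $N$ has volume $\gg N^{\sigma_0}$.
\end{enumerate}
\end{theorem}

The norm $\mathcal S$ is an $L^2$-norm of boundedly many derivatives, with a weight that is $O(\lambda_1^{-O(1)})$.

\begin{proposition}\label{prop:equi}
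There is an absolute $\sigma\in(0,1)$ with the following property. Let $\Pi$ and $q$ come from a good pair of a class with $e\mid f$, and let $L=L(\Pi,qe)$. Then for $0<\eta\le1$,
\[
\nu_L(\{\lambda_1\asymp\lambda_2\asymp\eta\})\ll\eta^6+\eta^{-O(1)}\rad(q)^{-\sigma}.
\]
\end{proposition}

\begin{proof}
We first show that a closed orbit $S\cdot L$ with $S\ne G$ has discriminant $N\gg\rad(q)$.

By Borel density, $\mathfrak s$ is defined over $\Q$. Let $C\in\mathrm{End}(V)$ be its Casimir operator with respect to $\mathsf B$. Contracting \eqref{eq:disc} with $\mathsf B$ shows that $NC$ preserves $L$. The operator $C$ is not scalar. Indeed, if $S=H$ or $S$ has type $A_2$, then $V\otimes\CC$ has both a trivial and a nontrivial summand. The only other possibility is type $A_1\times A_1$, where the eigenvalues on the summands of dimensions $4$ and $3$ are in the ratio $3:2$. Thus $C$ has the shape \eqref{eq:commutant}, and $\alpha-b$ belongs to a fixed finite set of nonzero rational matrices.

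Suppose that a large prime $p$ divides $q$ but not $N$. Since $(qe)^{-1}\Pi_\Z\subset L\subset(qe)^{-1}\Pi_\Z+L_0$, the operator $C$ preserves the reduction $\overline\Pi$ of $\Pi_\Z$ modulo $p$. By the proof of Lemma \ref{lem:plane}(3),
\[
\overline\Pi=\{(y\otimes\xi,t(y)):y\in n^\perp\},
\]
where $\xi\in\OO/p$ is nonzero with $\xi\bar\xi=0$. The linear function $t$ is nonzero by \eqref{eq:null2}. Now $C-b$ maps $\overline\Pi$ into the line $\overline\Pi\cap\{t=0\}$, by the rule $(y\otimes\xi,t)\mapsto(y\otimes(\alpha-b)\xi,0)$. This forces $(\alpha-b)\xi=0$. So $\xi$ spans the reduction of one of finitely many rational lines in $E$, which contradicts $\xi\bar\xi=0$ for large $p$. Hence $N\gg\rad(q)$.

Apply Theorem \ref{thm:EMV} with $V_1$ a small multiple of $\rad(q)^{\sigma_0}$; if $V_1<V_0$, the proposition is trivial. Then necessarily $S=G$. Let $\phi$ be a smooth majorant of the indicator function of $\{\lambda_1\asymp\lambda_2\asymp\eta\}$, obtained by enlarging the implied constants and convolving with a fixed bump function on $G$. Then $\mathcal S(\phi)\ll\eta^{-O(1)}$.

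It remains to compute the Haar measure of such a set. On a Siegel set, the split torus acts on $V$ with eigenvalues $t_1\ll t_2\ll t_1/t_2\ll1$ and their inverses. We have $\lambda_1\asymp t_1$ and $\lambda_2\asymp t_2$, and Haar measure is $t_1^4t_2^2\,d^\times t_1\,d^\times t_2$ in these variables. So $\phi$ has integral $O(\eta^6)$.
\end{proof}

\subsection{Obtaining the upper bounds: proofs of Theorems \ref{thm:lod} and \ref{thm:weighted}}
\begin{proof}[Proof of Theorem \ref{thm:lod}]
Since $e\le R$, Lemma \ref{lem:skew} disposes of the skew classes. Let $\mathcal N$ be the number of other classes with $e\mid f$.

Put $\Gamma=H\cap\mathrm{GL}(W_\Z)$. A class with a good pair gives a datum consisting of the action of $K$ on $W$ and the vectors $y,y'\in W$. Let $\mathcal T$ be the set of all $\Gamma$-translates of these data. No nontrivial element of $\Gamma$ commutes with $K$. So $\Gamma$ acts freely on $\mathcal T$, and Lemma \ref{lem:good} gives
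\begin{equation}\label{eq:lower}
\#(\Gamma\backslash\mathcal T)\gg\mathcal NZ^6(\log\log F)^{-8}.
\end{equation}
Let $\mathcal L(c)$ be the set of lattices $L(\Pi,qe)$ that arise from elements of $\mathcal T$ with a given value of $c$. It is stable under $\Gamma$, and by Lemmas \ref{lem:plane}(3) and \ref{lem:neighbor}(1),
\begin{equation}\label{eq:lattices}
\#\mathcal L(c)\ll2^{\omega(e)}q^2e^5(\log\log F)^3.
\end{equation}

Call $h\in H$ \emph{adapted} to an element of $\mathcal T$ if the norms $\|y\|$ and $|h^{-1}y|$ on $W\otimes\R=\R^3$ agree up to a factor $2$. Since $H$ acts transitively on the majorants of the quadratic form, the adapted $h$ have a fixed positive measure.

Let $h$ be adapted. The map $y\mapsto3\bar c\tau y$ multiplies lengths by $3|c|f^{1/2}$, and $Q(v)=0$ bounds $t$ in terms of $w$. Hence
\[
|h^{-1}v|\asymp|h^{-1}v'|\asymp|h^{-1}(v\wedge v')|^{1/2}\asymp Z^5F^{1/3}.
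\]
By \eqref{eq:q} and Lemmas \ref{lem:plane}(1) and \ref{lem:neighbor}(2), the lattice $h^{-1}L(\Pi,qe)$ lies in
\[
\mathcal Y:=\{\lambda_1\asymp\lambda_2\asymp\eta\},\qquad\eta:=Z^{-3}e^{-1}.
\]
A lattice in $\mathcal Y$ has $O(1)$ vectors of length $O(\eta)$, and $h^{-1}v/(qe)$ and $h^{-1}v'/(qe)$ are among them. So by Lemma \ref{lem:plane}(2), a given $h$ is adapted to $O(1)$ elements of $\mathcal T$ with given $c$ and $L$. Unfolding, we obtain
\[
\#(\Gamma\backslash\mathcal T)\ll\sum_c\int_{\Gamma\backslash H}\sum_{L\in\mathcal L(c)}\one_{\mathcal Y}(h^{-1}L)\,dh
\ll\sum_c\sum_{L\in\mathcal L(c)}\nu_L(\mathcal Y).
\]

Put $P=Z^8F^{1/3}$. There are $O(P)$ values of $c$, and $\sum_c\rad(q)^{-\sigma}\ll P^{1-\sigma/2}$ by Rankin's trick. As $\eta^{-1}\le F^{(3J+1)\theta}$, Proposition \ref{prop:equi} and \eqref{eq:lattices} give, for small $\theta$,
\[
\#(\Gamma\backslash\mathcal T)\ll2^{\omega(e)}P^3e^5\eta^6(\log\log F)^3=\frac{2^{\omega(e)}}eFZ^6(\log\log F)^3.
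\]
Comparing with \eqref{eq:lower} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
We use the decomposition of Erd\H os \cite{Erdos} and Shiu \cite{Shiu}. It suffices to treat $F<f\le2F$. Let $z=F^{\theta/2}$, and recall that all primes dividing $f$ are $1\bmod3$.

If the primes $p\le z$ dividing $f$ have product at most $z$, then
\[
\kappa^{\omega(f)}\ll\sum_{d\mid f,\ d\le z}(\kappa-1)^{\omega(d)},
\]
and Theorem \ref{thm:lod} gives an acceptable contribution.

Otherwise, multiply the prime factors of $f$ in increasing order until the product $e$ first exceeds $z$. Then $e\le z^2$, and the largest prime factor of $e$ lies in $(z^{1/(j+1)},z^{1/j}]$ for some $j\ge1$. We have $\kappa^{\omega(f/e)}\le\exp(Bj)$ for some $B=B(\kappa)$. With $\epsilon_j=(B+1)j/\log z$, the inequality $(e/z)^{\epsilon_j}\ge1$ gives
\[
\kappa^{\omega(f)}\le\exp(-j)\kappa^{\omega(e)}e^{\epsilon_j}
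\le\exp(-j)\sum_{\substack{d\mid f,\ d\le z^2\\ p\mid d\Rightarrow p\le z^{1/j}}}\ \prod_{p\mid d}(\kappa p^{\epsilon_j}-1).
\]
Here $p^{\epsilon_j}=1+O(j\log p/\log z)$. By Theorem \ref{thm:lod} and Mertens' estimates, each $j$ contributes $\ll\exp(-j)F(\log F)^{\kappa-1}(\log\log F)^A$. Summing over $j$ completes the proof.
\end{proof}

\section{The number of tetrahedral newforms}\label{sec:count}
\subsection{Reduction to a Dirichlet series}
By Deligne--Serre \cite{DS} and Langlands \cite{Langlands}, tetrahedral newforms of level $N$ correspond bijectively to odd representations $\rho\colon G_\Q\to\mathrm{GL}_2(\CC)$ of conductor $N$ with projective image $A_4$, up to isomorphism. Fix $A_4\subset\mathrm{PGL}_2(\CC)$. Its centralizer is trivial and its normalizer is $S_4$. So $24T(X)$ counts pairs $(\varphi,\rho)$, where $\varphi\colon G_\Q\twoheadrightarrow A_4$ is \emph{odd} (nontrivial on complex conjugation), and $\rho$ is a lift of $\varphi$ of conductor at most $X$.

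By a theorem of Tate \cite[Theorem 5]{Serre}, one may choose local lifts $\rho_p$ of $\varphi_p=\varphi|_{G_{\Q_p}}$ freely, almost all unramified, and there is then a unique global lift that agrees with them on the inertia groups. Put
\[
Z_p(\varphi_p,s):=\sum p^{-a(\rho_p)s},
\]
where $a$ is the conductor exponent, and the sum runs over the restrictions to inertia of the lifts of $\varphi_p$. These restrictions form a torsor under the characters of $\Z_p^\times$.

Let $\phi^*(n)$ be the number of primitive characters modulo $n$. If $\varphi_p$ is unramified, then $Z_p$ equals
\[
Z_p^0(s):=\sum_{k\ge0}\phi^*(p^k)p^{-2ks}=\frac{(1-p^{-2s})^2}{1-p^{1-2s}}.
\]
Suppose that $\varphi_p$ is tamely ramified. If its image is cyclic, then its lifts are sums of two characters, and exactly two twists have conductor $p$. Otherwise its image is the Klein group $V_4$, and its lifts are irreducible. Thus
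\begin{equation}\label{eq:Zp}
Z_p(\varphi_p,s)=\sum_{k\ge2}\phi^*(p^k)p^{-2ks}+
\begin{cases}2p^{-s}+(p-3)p^{-2s},&\text{cyclic image},\\(p-1)p^{-2s},&\text{image }V_4.\end{cases}
\end{equation}

We shall use two systems of local weights. The first is $w_p(\varphi_p,s)=Z_p(\varphi_p,s)/Z_p^0(s)$. The second is obtained by replacing the coefficients of this power series in $p^{-s}$ by their absolute values. In both systems the weights are positive and continuous for $s\ge1$, and they equal $1$ if $\varphi_p$ is unramified. For $p\ge5$ and $\varphi_p$ ramified, they depend only on whether the image is cyclic, and
\begin{equation}\label{eq:wp}
w_p(\varphi_p,s)=t_p+\varepsilon(\varphi_p)p^{-s}+O(p^{-1-s}),\qquad t_p:=p^{-s}+p^{1-2s}.
\end{equation}
Here $\varepsilon=1$ if the image is cyclic, and $\varepsilon=-1$ otherwise.

\begin{proposition}\label{prop:series}
For either system of weights we have, as $s\to1^+$,
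\[
D(s):=\sum_{\substack{\varphi\colon G_\Q\twoheadrightarrow A_4\\ \varphi\textup{ odd}}}\prod_pw_p(\varphi_p,s)\ \sim\ 3\prod_p\frac1{12}\sum_{\varphi_p\colon G_{\Q_p}\to A_4}w_p(\varphi_p,s).
\]
The right side is asymptotic to a positive multiple of $(s-1)^{-5}$.
\end{proposition}

For $p\ge5$ there are $12$ unramified $\varphi_p$. Of the ramified ones, $6$ have image $C_2$ and $6$ have image $V_4$, and if $p\equiv1\bmod3$ then $24$ have image $C_3$. So the factor at $p$ is
\[
1+t_p+2(t_p+p^{-s})\one_{p\equiv1\bmod3}+O(p^{-2}),
\]
which gives the last assertion. We prove the first in \S\S\ref{ss:tools}--\ref{ss:main}. Throughout, $s$ is close to $1$ and $\ell:=\log(1/(s-1))$.

\subsection{Poisson summation and short Euler products}\label{ss:tools}
Let $M$ be a finite Galois module with Cartier dual $M^*$. Give each point of $H^1(\Q_v,M)$ the mass $1/\#H^0(\Q_v,M)$, and define Fourier transforms by local Tate duality. Poitou--Tate duality gives the Poisson formula (see Alberts--O'Dorney \cite{AO})
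\begin{equation}\label{eq:poisson}
\frac1{\#H^0(\Q,M)}\sum_{\alpha\in H^1(\Q,M)}\prod_vw_v(\alpha)=\frac1{\#H^0(\Q,M^*)}\sum_{\beta\in H^1(\Q,M^*)}\prod_v\widehat w_v(\beta),
\end{equation}
provided that almost every $w_p$ is the indicator function of the unramified classes. In our three applications both sides converge absolutely for $s>1$, and \eqref{eq:poisson} follows by truncating the weights and passing to the limit.

Consider the family consisting of the cubic Dirichlet characters and the irreducible three-dimensional Artin representations with image $A_4$. The latter are induced from quadratic characters of cyclic cubic fields, so all members are cuspidal automorphic. For a member $r$, write $Q_r$ for its conductor and $\lambda_r(p)$ for the trace of Frobenius.

\begin{lemma}\label{lem:L}
There is a constant $B$ and a set of \emph{exceptional} members, $O(Q^{1/10})$ of which have conductor at most $Q$, such that every other member satisfies
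\[
\sum_{p>y}\lambda_r(p)p^{-s}\ll\frac1{\log y},\qquad L(s,r)\ll(\log\log Q_r)^3
\]
for $1<s\le3$ and $(\log Q_r)^B\le y\le Q_r$. Every member satisfies $L(s,r)\ll(\log Q_r)^3$ in this range of $s$.
\end{lemma}

\begin{proof}
The last bound is standard. By the zero density theorem of Kowalski--Michel \cite[Theorem 2]{KM}, there is $b>0$ such that, outside a set of the stated size, $L(\cdot,r)$ has no zeros with real part at least $1-2b$ and imaginary part at most $(\log Q_r)^3$ in absolute value. We also declare boundedly many members of small conductor to be exceptional.

The Borel--Carath\'eodory theorem gives $\log L\ll\log Q_r$ in the rectangle of half the width and half the height. Shifting the contour in $\int\log L(s+u,r)\Gamma(u)y^u\,du$ within this rectangle gives
\[
\sum_p\lambda_r(p)p^{-s}(1-\exp(-p/y))\ll y^{-b/2}
\]
for $B=2/b$. Replacing the smooth cutoff by a sharp one costs $O(1/\log y)$. The bound for $L(s,r)$ follows on taking $y=(\log Q_r)^B$.
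\end{proof}

\subsection{Bounding the dual terms}
Each surjection $\varphi$ lies over a nontrivial $\chi\colon G_\Q\to A_4/V_4$. Let $K$ be the field cut out by $\chi$, let $f=f_K$, and let $M_\chi$ be $V_4$ with the action given by $\chi$. Then $M_\chi^*\simeq M_\chi$ and $H^0(\Q,M_\chi)=0$. The lifts of $\chi$ to $A_4$ are the cocycles with values in $M_\chi$, four in each class, and the odd ones are surjective. Taking $w_\infty$ to be the indicator function of the nonzero classes, \eqref{eq:poisson} gives
\begin{equation}\label{eq:dual}
D(s)=4\sum_{\chi\ne1}\ \sum_{\beta\in H^1(\Q,M_\chi)}\prod_v\widehat w_v(\beta).
\end{equation}

\begin{lemma}\label{lem:dual}
The terms with $\beta\ne0$ contribute $\ll(s-1)^{-4}\ell^{O(1)}$ to \eqref{eq:dual}.
\end{lemma}

\begin{proof}
A class $\beta\ne0$ defines a three-dimensional representation $r_\beta$ with image $A_4$, and each representation arises $O(1)$ times. Its conductor is $\asymp(fd)^2$, where $d=d(\beta)$ is the product of the primes $p\ge5$ at which the class $\beta$ is ramified.

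Let $p\ge5$. If $p$ is not split in $K$, then $H^1(\Q_p,M_\chi)=0$. So $\widehat w_p=1$ if $p$ is inert, and $\widehat w_p\le3p^{-s}(1+O(1/p))$ if $p\mid f$.

If $p$ is split, then $H^1(\Q_p,M_\chi)=\mathrm{Hom}(\Q_p^\times,V_4)$ is the space of $2\times2$ matrices over $\mathbb F_2$, and $\varepsilon=(-1)^{\det}$. Let $\one_{\rm ur}$ be the indicator function of the unramified subgroup, which is its own Fourier transform. By \eqref{eq:wp},
\[
w_p=\one_{\rm ur}+t_p(1-\one_{\rm ur})+p^{-s}(\varepsilon-\one_{\rm ur})+O(p^{-1-s}).
\]
The constant function $1$ has transform $4\cdot\one_{\{0\}}$. Since $\det$ is a nondegenerate quadratic form, we have $|\widehat\varepsilon|=1$. Moreover $\varepsilon-\one_{\rm ur}$ sums to zero on each coset of the unramified subgroup, so its transform vanishes on that subgroup. We conclude that
\[
\widehat w_p(\beta)=\begin{cases}1+t_p\lambda_{r_\beta}(p)+O(p^{-1-s}),&p\nmid6fd,\\ \pm p^{-s}+O(p^{-1-s}),&p\mid d.\end{cases}
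\]
The term indexed by $(\chi,\beta)$ is therefore
\[
\ll3^{\omega(f)}(fd)^{-s}(\log\log fd)^{O(1)}\,|L(s,r_\beta)L(2s-1,r_\beta)|.
\]
By Lemma \ref{lem:L}, the exceptional $r_\beta$ contribute $O(1)$. For the others we use that $(\log\log n)^kn^{-(s-1)/2}\ll_k\ell^k$. With $s'=(1+s)/2$, it remains to bound
\begin{equation}\label{eq:second}
\sum_{\chi\ne1}3^{\omega(f)}f^{-s'}\sum_{\beta\in H^1(\Q,M_\chi)}d(\beta)^{-s'}.
\end{equation}

We apply \eqref{eq:poisson} to the inner sum. The local weights are constant at $2$, $3$ and $\infty$, and elsewhere they are invariant under unramified classes. So the dual sum is supported on classes $\gamma$ that are unramified everywhere. These inject into the quadratic characters of $\mathrm{Cl}(K)$, so there are at most $h_2(K)$ of them. The term $\gamma=0$ is $\ll\zeta(s')|L(s',\chi)|^2$, and every other term is $\ll|L(s',r_\gamma)|$, up to factors $(\log\log f)^{O(1)}$.

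The exceptional $\chi$ and $r_\gamma$ contribute $O((s-1)^{-1})$ to \eqref{eq:second}. The rest contribute
\[
\ll\frac1{s-1}\sum_K\frac{3^{\omega(f_K)}h_2(K)(\log\log f_K)^{O(1)}}{f_K^{s'}}\ll(s-1)^{-4}\ell^{O(1)},
\]
by Theorem \ref{thm:weighted} with $\kappa=3$ and partial summation.
\end{proof}

\subsection{The main term}\label{ss:main}
For $\chi_p\colon G_{\Q_p}\to A_4/V_4$, put $u_p(\chi_p):=\frac14\sum w_p(\varphi_p,s)$, the sum running over the lifts of $\chi_p$. Since $\widehat w_\infty(0)=3/4$, the terms with $\beta=0$ in \eqref{eq:dual} add up to
\[
3\sum_{\chi\ne1}\prod_pu_p(\chi_p).
\]
For $p\ge5$ we have
\[
u_p(\chi_p)=O(p^{-1-s})+\begin{cases}1+t_p(1+\chi(p)+\bar\chi(p)),&\chi_p\text{ unramified},\\t_p+p^{-s},&\chi_p\text{ ramified}.\end{cases}
\]
The omitted term $\chi=1$ would have size $(s-1)^{-6}$, so we truncate before completing the sum. Let $y=(s-1)^{-3B}$. For $p>y$ and unramified $\chi_p$, let $u_p^\flat(\chi_p)$ be the average of $u_p$ over the three unramified characters. In all other cases put $u_p^\flat=u_p$.

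Suppose that $\chi$ is not exceptional and $(s-1)^{-1/2}\le\log f\le(s-1)^{-2}$. Then Lemma \ref{lem:L} gives $\prod_pu_p=(1+o(1))\prod_pu_p^\flat$, uniformly in $\chi$. For every $\chi\neq1$, both products are
\[
\ll(s-1)^{-2}3^{\omega(f)}f^{-s}(\log\log f)^{O(1)}\big(\ell^{O(1)}+|L(s,\chi)L(2s-1,\chi)|^2\big).
\]
So the remaining $\chi\ne1$ contribute $\ll(s-1)^{-7/2}\ell^{O(1)}$ to either sum. Also $\prod_pu_p^\flat(1)\ll(s-1)^{-2}\ell^{O(1)}$. It therefore suffices to evaluate $\sum_\chi\prod_pu_p^\flat(\chi_p)$, with $\chi=1$ included.

By \eqref{eq:poisson} with $M=\Z/3\Z$, this sum equals
\[
\sum_{n\ge1\text{ cubefree}}\ \prod_p\frac13\sum_{\chi_p}u_p^\flat(\chi_p)\chi_p(n).
\]
The term $n=1$ is the Euler product in Proposition \ref{prop:series}. Let $n>1$. At $p\mid n$ the local factor is $O(1/p)$, and it vanishes if $p>y$. At $p\nmid6n$ it is
\[
1+t_p+(2p^{-s}+p^{1-2s})a_n(p)+O(p^{-2}),
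\]
where $a_n(p)$ is the coefficient of the entire Hecke $L$-function $\zeta_{\Q(n^{1/3})}/\zeta$. This $L$-function is $O((\log n)^2)$ for $s>1$. The terms $n>1$ thus contribute
\[
\ll(s-1)^{-2}\sum_{\substack{n\text{ cubefree}\\p\mid n\Rightarrow p\le y}}(\log n)^6\prod_{p\mid n}\frac{O(1)}p\ll(s-1)^{-2}\ell^{O(1)}.
\]
Together with Lemma \ref{lem:dual}, this proves Proposition \ref{prop:series}.

\subsection{Obtaining the asymptotic: proof of Theorem \ref{thm:main}}
Write $D(s)=\sum d_nn^{-s}$ for the first system of weights, and let $d_n^*$ be the coefficients for the second. Then $|d_n|\le d_n^*$. We apply Karamata's Tauberian theorem, together with Proposition \ref{prop:series}, to the nonnegative sequences $d_n^*$ and $d_n+d_n^*$. If $D(s)\sim C_1(s-1)^{-5}$, this gives
\begin{equation}\label{eq:karamata}
\sum_{n\le X}\frac{d_n}n\sim\frac{C_1}{5!}(\log X)^5,\qquad\sum_{n\le X}\frac{d_n^*}n\sim\frac{C_1^*}{5!}(\log X)^5
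\end{equation}
for some $C_1^*>0$.

We have $\prod_pZ_p^0(s)=\zeta(2s-1)/\zeta(2s)^2$. If $C_0$ is its residue at $s=1$, then $\sum_{k^2\le Y}\phi^*(k)=C_0Y+O(Y^{3/4})$. Hence
\[
24T(X)=\sum_{n\le X}d_n\sum_{k^2\le X/n}\phi^*(k)
=C_0X\sum_{n\le X}\frac{d_n}n+O\bigg(X\sum_{n\le X}\frac{d_n^*}n\Big(\frac nX\Big)^{1/4}\bigg).
\]
Splitting the last sum at $X^{1-\epsilon}$ and using \eqref{eq:karamata}, we see that the error term is $o(X(\log X)^5)$.

To identify $C_0C_1$, put $\mm_p(s)=\frac1{12}\sum_{\varphi_p}Z_p(\varphi_p,s)$. For $p\ge5$ we have
\[
\mm_p(s)=1+\big(3+2(\tfrac p3)\big)p^{-s}+\big(3+(\tfrac p3)\big)p^{1-2s}+O(p^{-2}).
\]
Comparing with $\zeta(s)^3\zeta(2s-1)^3$ gives
\[
C_0C_1=\lim_{s\to1^+}3(s-1)^6\prod_p\mm_p(s)=\frac38\prod_p\Big(1-\frac1p\Big)^6\mm_p(1).
\]
Since $\frac38\cdot\frac1{24\cdot5!}=\frac1{7680}$, Theorem \ref{thm:main} follows once we check that $\mm_p(1)=\mm_p$.

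\subsection{Evaluating the local masses}
At $s=1$ we have $Z_p^0=1+p^{-1}-p^{-2}-p^{-3}$, and the two values in \eqref{eq:Zp} are $3p^{-1}-2p^{-2}-p^{-3}$ and $p^{-1}-p^{-3}$. With the multiplicities listed after Proposition \ref{prop:series}, this gives the stated $\mm_p$ for $p\ge5$.

Now let $p$ be $2$ or $3$, and let $\psi$ run over the characters of $\Z_p^\times$. If $\varphi_p$ has cyclic image and corresponds to a character $\chi$, then
\[
Z_p(\varphi_p,1)=\sum_\psi p^{-a(\psi)-a(\psi\chi)}.
\]
Otherwise the lifts are irreducible. If $a_0$ is their least conductor exponent, then
\[
Z_p(\varphi_p,1)=\sum_\psi p^{-\max(a_0,2a(\psi))}.
\]
Here $a_0$ is even exactly when the lifts are induced from the unramified quadratic extension, and the adjoint representation has conductor exponent $2\lceil a_0/2\rceil$; see \cite[\S3]{Tunnell} and \cite[Theorem 6.5]{BHK}.

The adjoint conductor is the discriminant of the associated quartic algebra. Over $\Q_2$ there are seven biquadratic fields, with discriminant exponents $4,6,6,8,8,8,8$, and one quartic $A_4$-field, with exponent $6$. Over $\Q_3$ there is no $A_4$-extension. We obtain the following values.

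\begin{center}
\begin{tabular}{c|l|c|c}
$p$&Type of $\varphi_p$&Number&$Z_p(\varphi_p,1)$\\ \hline
$2$&unramified&$12$&$9/8$\\
&$C_2$, conductor $4$&$6$&$9/16$\\
&$C_2$, conductor $8$&$12$&$11/32$\\
&$V_4$, $a_0=4$&$6$&$3/16$\\
&$V_4$, $a_0=6$&$12$&$3/32$\\
&$V_4$, $a_0=7$&$24$&$1/16$\\
&$A_4$, $a_0=5$&$24$&$1/8$\\ \hline
$3$&unramified&$12$&$32/27$\\
&$C_2$, conductor $3$&$6$&$20/27$\\
&$V_4$, $a_0=2$&$6$&$8/27$\\
&$C_3$, conductor $9$&$24$&$28/81$
\end{tabular}
\end{center}

Summing and dividing by $12$ gives $\mm_2(1)=37/16$ and $\mm_3(1)=194/81$. This completes the proof of Theorem \ref{thm:main}.

\end{document}
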